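\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newenvironment{enumalph}
{\begin{enumerate}\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}}
{\end{enumerate}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\textup{al}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defi}[1]{\textsf{#1}}

\begin{document}

\title{Prym varieties with everywhere good reduction over~cubic~fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

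\begin{abstract}
For every $g\geq 5$, we construct abelian varieties of dimension~$g$ with geometric endomorphism ring~$\Z$ that have everywhere good reduction over a positive proportion of all cubic fields, and whose isogeny classes over these fields contain no principally polarized member.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Every nonzero abelian variety over~$\Q$ has a prime of bad reduction, by the theorem of Abrashkin \cite{Abrashkin} and Fontaine \cite{Fontaine}. The same holds over various other fields of small discriminant \cite{Schoof}, and under the generalized Riemann hypothesis Brumer--Kramer \cite{BK} have found many thousands of such fields. On the other hand, the local--global principle of Rumely \cite{Rumely} supplies abelian varieties with everywhere good reduction in abundance, but over number fields whose degree is not controlled. One would like to know how large the degree really has to be. Products of elliptic curves and factors of modular Jacobians give examples of large dimension over small fields, and they all have many endomorphisms. So let $d(g)$ be the least degree of a number field carrying an abelian variety of dimension~$g$ with everywhere good reduction and with geometric endomorphism ring~$\Z$.

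The known explicit constructions are in low dimension. Elliptic curves with everywhere good reduction exist over many quadratic and cubic fields; see Clemm--Trebat-Leder \cite{CT} and Takeshi \cite{Takeshi}. Abelian surfaces with real multiplication and everywhere good reduction over real quadratic fields were studied by Demb\'el\'e--Kumar \cite{DK} and Demb\'el\'e \cite{Dembele}. One of them, defined over $\Q(\sqrt{61})$, has no principal polarization in its isogeny class; it was realized as a Prym variety by Mascot--Sijsling--Voight \cite{MSV}. D\k{a}browski--Sadek \cite{DS} gave infinite families in genus~$2$ over quadratic fields, including a Jacobian without extra endomorphisms. Thus $d(1)=d(2)=2$, but we know of no earlier bound for $d(g)$ that is independent of~$g$. Here we prove that $d(g)\leq 3$ for all $g\geq 5$, by means of an explicit family of Prym varieties. Like the surface over $\Q(\sqrt{61})$, they cannot be principally polarized, even after an isogeny.

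Write $g+1=2m+c$ with $c\in\{0,1\}$, and put $q:=4^{1+c}$ and $\eps:=q^{m+1}/2$. To a vector $a=(a_2,\dots,a_m)\in\Z^{m-1}$ we attach $a_1:=\sum_{j=2}^m(-1)^jq^{j-1}a_j$ and the polynomials
\begin{equation}\label{eqn:polys}
\begin{aligned}
P_0(t)&:=t^m+a_1t^{m-1}+\dots+a_m,\\
P(s)&:=q^mP_0\bigl((s-1)/q\bigr),\\
F(z)&:=(1+cz)\,P(-z^2/27)+\eps z.
\end{aligned}
\end{equation}
Let $X$ be the smooth projective curve over~$\Q$ with affine equation
\begin{equation}\label{eqn:X}
X\colon\quad y^6=(-1)^c\,\frac{F(z)}{F(-z)}.
\end{equation}
The group $\mu_6$ acts on~$X$ by scaling~$y$, and $X$ has the involution $\sigma\colon(z,y)\mapsto(-z,(-1)^c/y)$. Let $B\subseteq\Jac(X)$ be the identity component of $\ker(\zeta^2-\zeta+1)$, where $\zeta$ generates~$\mu_6$. Our Prym variety is $A=A_a:=(1+\sigma)B$.

\begin{thm}\label{thm:main}
Let $g\geq 5$. There is a set $\mathcal{A}\subseteq\Z^{m-1}$ of positive density such that the varieties $A=A_a$ with $a\in\mathcal{A}$ have the properties below.
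\begin{enumalph}
\item $A$ is an abelian variety of dimension~$g$ over~$\Q$, and $\End(A_{\Q^\al})=\Z$.
\item $A$ has good reduction at $2$ and~$3$, and at each prime of bad reduction, inertia acts through a group of order~$3$.
\item Let $N$ be the product of the bad primes. Then $A$ has everywhere good reduction over any number field in which all primes above~$N$ have ramification index divisible by~$3$. These fields include $\Q(\sqrt[3]{N})$, and a positive proportion of the cubic fields of either signature.
\item Let $K$ be a number field with $K\cap\Q(A[3])=\Q$; this excludes only finitely many cubic fields. Then every polarization over~$K$ of every abelian variety $K$-isogenous to~$A_K$ has degree divisible by~$3$.
\item The varieties $A_a$ lie in infinitely many isogeny classes over~$\Q^\al$.
\end{enumalph}
\end{thm}

Cubic fields are ordered by the absolute value of the discriminant. Imposing the ramification conditions for several varieties at once gives the following.

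\begin{corollary}\label{cor:main}
For each $M\geq5$, a positive proportion of cubic fields~$K$ carry, in every dimension~$g$ with $5\leq g\leq M$, at least $M$ geometrically nonisogenous abelian varieties with everywhere good reduction, geometric endomorphism ring~$\Z$, and no principal polarization in their $K$-isogeny class. In particular, $d(g)\in\{2,3\}$ for all $g\geq5$.
\end{corollary}

These results are unconditional. We do not decide between the values $2$ and~$3$, and our family has too few parameters to treat $g=3,4$.

Good reduction is usually arranged by making a discriminant equal to a unit, a Diophantine problem that becomes very hard as~$g$ grows. We avoid this problem. When two branch points of~\eqref{eqn:X} collide, the Prym variety degenerates only if a zero meets a pole; when two zeros meet, the monodromy has order~$3$. The shape of~$F$ keeps zeros and poles apart modulo every prime $p\geq5$, for all values of the parameters. The discriminant of~$F$ may therefore be divisible by any such prime, and we only need to avoid triple roots, a condition of codimension~$2$. At the primes $2$ and~$3$ the zeros and poles do collide, but the constants $q$, $\eps$, and~$27$ place them at just the right distance for the cover to reduce to an Artin--Schreier cover, with no loss of cohomology.

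Several ingredients are classical. The finite monodromy of cyclic covers at a collision is the basis of the work of Deligne--Mostow \cite{DM}, and the passage from Kummer to Artin--Schreier covers is that of Sekiguchi--Oort--Suwa \cite{SOS}. For abelian varieties cut out of dihedral covers, see Ellenberg \cite{Ellenberg}. Our obstruction to polarizations is a parity count of the kind used by Howe \cite{Howe} and Silverberg--Zarhin \cite{SZ}, whose examples are built from twisted powers and so are not geometrically simple.

\subsection*{Contents}
Section \ref{sec:family} sets up the family. In Section \ref{sec:reduction}, we find the action of inertia, first away from~$6$ and then at $3$ and~$2$. Section \ref{sec:monodromy} computes the endomorphisms of the generic member from its monodromy, and Section \ref{sec:polarization} examines the kernel of its polarization. In Section \ref{sec:sieve}, we choose the parameters and prove Theorem \ref{thm:main}.

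\section{Constructing the family}\label{sec:family}

We first record the basic geometry of~$X$, and then the tool that we use to detect good reduction of~$B$.

\subsection*{Conventions}
We write $K^\al$ for an algebraic closure of a field~$K$ and $\Gal_K$ for its absolute Galois group. The letter $\omega$ denotes a primitive cube root of unity. Unless coefficients are shown, $H^1$ means geometric \'etale cohomology with coefficients in $\Q_\ell^\al$, where $\ell$ differs from the residue characteristic at hand. The \defi{primitive part} of a representation of~$\mu_6$ is the sum of its eigenspaces for the two faithful characters $\psi$ and~$\psi^{-1}$. Densities in $\Z^{m-1}$ are taken with respect to expanding cubes.

\subsection*{Setup}
Fix $g\geq5$, and put $n:=g+1=2m+c$ and $e:=(-1)^c$, so that $m\geq3$. The definition of~$a_1$ says exactly that $P(0)=(-1)^m$. Thus
\begin{equation}\label{eqn:b}
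P(s)=s^m+b_{m-1}s^{m-1}+\dots+b_1s+(-1)^m,
\end{equation}
and $(a_2,\dots,a_m)$ and $(b_1,\dots,b_{m-1})$ are two systems of coordinates on the same affine space~$S$ over $\Z[1/6]$.

\begin{lemma}\label{lem:coprime}
At every point of~$S$, the polynomial $F(z)$ has degree~$n$ and is coprime to~$F(-z)$.
\end{lemma}

\begin{proof}
The leading coefficient of~$F$ is $(-1/27)^m$. At a common root~$z$ we would have $2P(-z^2/27)=F(z)+F(-z)=0$, hence $\eps z=0$. But $F(0)=(-1)^m$.
\end{proof}

Let $U\subseteq S$ be the open set where $F$ is separable, and write $\phi(z):=eF(z)/F(-z)$. Over~$U$, the curves $y^6=\phi(z)$ form a smooth projective family of covers of~$\PP^1$, totally ramified at $2n$ points.

Recall that for a tame cover $y^6=f(z)$ of~$\PP^1$, connected or not, with $j\geq1$ branch points, the $\psi$-eigenspace of~$H^1$ has dimension $j-2$. Now $H^1(B)$ is the primitive part of $H^1(X)$, so
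\begin{equation}\label{eqn:dimB}
\dim H^1(B)=2(2n-2)=4g.
\end{equation}
The subvariety $B$ does not depend on the choice of~$\zeta$, so $B$ and~$A$ are defined over the ground field. Since $\sigma\zeta\sigma=\zeta^{-1}$, the endomorphism $\sqrt{-3}:=2\zeta-1$ of~$B$ anticommutes with~$\sigma$ and gives an isogeny from $(1+\sigma)B$ to $(1-\sigma)B$. Hence $\dim A=g$, and over any base containing~$\omega$ we have
\begin{equation}\label{eqn:BA}
B\sim A^2,\qquad H^1(A)\simeq H^1(B)^\sigma\simeq H^1(X)_\psi.
\end{equation}

\subsection*{Reading off cohomology from components}
Let $L$ be a complete discretely valued field of characteristic~$0$ with algebraically closed residue field~$k$, and let $X$ come from a point of~$U(L)$. Let $L'$ be a finite Galois extension of~$L$ containing~$\omega$, and let $\Gamma$ be the finite group of automorphisms of the function field $L'(X)$ generated by $\mu_6$, $\sigma$, and $\Gal(L'\,|\,L)$. By a \defi{component} we mean a discrete valuation~$v$ of $L'(X)$ that extends the valuation of~$L'$ and whose residue field is the function field of a smooth projective curve~$Y_v$ over~$k$.

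\begin{lemma}\label{lem:components}
Let $\Sigma$ be a finite $\Gamma$-stable set of components, and suppose that the primitive part~$E$ of $\bigoplus_{v\in\Sigma}H^1(Y_v)$ has dimension~$4g$. Then $B$ has good reduction over~$L'$, and $H^1(B)\simeq E$ as representations of~$\Gamma$.
\end{lemma}

\begin{proof}
For each $v\in\Sigma$, choose a function whose residue at~$v$ is transcendental over~$k$. These functions and their $\Gamma$-translates map $X_{L'}$ to a product of projective lines over the valuation ring of~$L'$. Normalizing the closure of the image in $L'(X)$ gives a normal projective model~$\mathcal{X}$ with an action of~$\Gamma$, in which the $Y_v$ are normalizations of distinct components of the special fiber~$\mathcal{X}_k$. The restriction map $H^1(\mathcal{X}_k)\to\bigoplus_vH^1(Y_v)$ is surjective. The specialization map
\[ H^1(\mathcal{X}_k)=H^1(\mathcal{X},\Q_\ell^\al)\to H^1(X)^{\Gal_{L'}} \]
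is injective, because $\mathcal{X}$ is normal and so the image of $\pi_1(X_{L^\al})$ in $\pi_1(\mathcal{X})$ has finite index. Hence $E$ is a $\Gamma$-equivariant subquotient of $H^1(B)^{\Gal_{L'}}$. By \eqref{eqn:dimB} it is all of $H^1(B)$, and the criterion of N\'eron--Ogg--Shafarevich \cite{ST} applies.
\end{proof}

\section{Computing the reduction}\label{sec:reduction}

We now apply Lemma \ref{lem:components} three times. Throughout this section, $L$ and~$k$ are as above, $R$ is the valuation ring of~$L$, and $F$ is separable over~$L$.

\subsection*{Away from $2$ and $3$}
The first computation will be used both for $p$-adic fields and for Laurent series over~$\C$.

\begin{proposition}\label{prop:tame}
Suppose that $6\in R^\times$, that the parameters lie in~$R$, and that the reduction $\overline{F}$ has no root of multiplicity at least~$3$. Then $\Gal_L$ acts on $H^1(A)$ through a group of order dividing~$3$.

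If moreover the discriminant of~$F$ has valuation~$1$, then this group is generated by an element with eigenvalues $\omega,\omega^2,1,\dots,1$.
\end{proposition}

\begin{proof}
Let $\pi$ be a uniformizer and $L':=L(\pi^{1/6})$. Let $\gamma\in\Gal(L'\,|\,L)$ multiply $\pi^{1/6}$ by a primitive sixth root of unity~$\zeta$. Let $r$ be the number of double roots of~$\overline{F}$.

The components above the Gauss valuation in~$z$ make up the curve $y^6=\overline{\phi}(z)$, on which $\gamma$ acts trivially. By Lemma \ref{lem:coprime} this cover has $2(n-r)$ branch points, so it contributes $4(n-r)-4$ to the dimension of the primitive part.

At a double root of~$\overline{F}$, Hensel's lemma gives a factor $(z-z_0)^2-\delta$ of~$F$, with $z_0\in R$ and with $\delta$ of valuation $d\geq1$. Substitute $z=z_0+\pi^{d/2}x$ and $y=\pi^{d/6}\eta$. Above the Gauss valuation in~$x$ we find the genus~$2$ curve
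\[ \eta^6=u(x^2-\delta_0),\qquad u,\delta_0\in k^\times. \]
This cover has three branch points, so each faithful character occurs once in its~$H^1$. The element $\gamma$ acts by $(x,\eta)\mapsto((-1)^dx,\zeta^{-d}\eta)$. As $x\mapsto-x$ is the hyperelliptic involution, the eigenvalues of~$\gamma$ on the primitive part are $(-\psi(\zeta))^{\pm d}$, that is, $\omega^{\pm d}$. The involution $\sigma$ carries this component to a second one, lying over the double pole $-\overline{z}_0$ of~$\overline{\phi}$.

The total dimension is $4(n-r)-4+4r=4g$, so Lemma \ref{lem:components} applies, and $\gamma^3$ acts trivially on~$H^1(B)$. If the discriminant has valuation~$1$, then $r=d=1$. In that case $\omega$ and $\omega^2$ each occur twice on $H^1(B)$, and so once on $H^1(A)$ by~\eqref{eqn:BA}.
\end{proof}

\subsection*{At the prime $3$}
For the two remaining primes we change coordinates. Let $\varpi^2=-3$, $\theta:=3\varpi$, and $w:=z/\theta$, so that $-z^2/27=w^2$. Dividing the numerator and denominator of~$\phi$ by $P(w^2)$ gives
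\begin{equation}\label{eqn:h}
\phi=e\,\frac{1+\theta h}{1-\theta h},\qquad h:=cw+\frac{\eps w}{P(w^2)}.
\end{equation}
We use the following standard fact: in characteristic~$p$, if a rational function~$f$ on~$\PP^1$ has exactly $j\geq1$ poles, all simple, then $\xi^p-\xi=f$ is an irreducible curve of genus $(p-1)(j-1)$.

\begin{proposition}\label{prop:three}
If $a\in\Z_3^{m-1}$ and $P$ is separable modulo~$3$, then $A$ has good reduction over~$\Q_3$.
\end{proposition}

\begin{proof}
Let $L$ be the completed maximal unramified extension of~$\Q_3$, let $L':=L(\varpi)$, and let $\gamma$ generate $\Gal(L'\,|\,L)$. Choose $u\in R$ with $u^2=e$. The function $h$ is integral for the Gauss valuation in~$w$. Since $P(0)=\pm1$, the polynomial $P(w^2)$ is separable modulo~$3$, so $\overline{h}$ has exactly $2m+c=n$ poles, all simple.

In the completion of $L'(w)$ we may write $\phi=u^6(1+\theta\kappa)^2$ with $\overline{\kappa}=\overline{h}$. The equation of~$X$ splits into the two cubic equations $(\pm y/u)^3=1+\theta\kappa$. The substitution $\pm y/u=1+\varpi\eta$ turns each of them into
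\[ \eta+\varpi\eta^2-\eta^3=\kappa. \]
So there are two components above the Gauss valuation, distinguished by $y/u\equiv\pm1$, and each is the curve $\eta-\eta^3=\overline{h}$ of genus $2(n-1)=2g$. They are exchanged by $-1\in\mu_6$, and the quotient of each by~$\mu_3$ is the $w$-line. The primitive part therefore has dimension~$4g$.

Both $\gamma$ and~$\sigma$ send $w$ to~$-w$. The first fixes $y/u$ and negates~$\varpi$, while the second inverts $y/u$ and fixes~$\varpi$. So both preserve each component and act on it by $(w,\eta)\mapsto(-w,-\eta)$. By Lemma \ref{lem:components}, inertia acts on $H^1(B)$ through~$\langle\gamma\rangle$, with $\gamma$ acting as~$\sigma$. It therefore acts trivially on $H^1(A)\simeq H^1(B)^\sigma$.
\end{proof}

\subsection*{At the prime $2$}

\begin{proposition}\label{prop:two}
If $a\in\Z_2^{m-1}$ and $P_0$ is separable modulo~$2$, then $A$ has good reduction over~$\Q_2$.
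\end{proposition}

\begin{proof}
Let $L=L'$ be the completed maximal unramified extension of~$\Q_2$. It contains~$\theta$, and $\overline{\theta}=1$.

Suppose that for some coordinate~$x$ on the line we have $\phi=u^6(1+4\kappa)$, where $u\in R^\times$, the function $\kappa$ is integral for the Gauss valuation in~$x$, and $\overline{\kappa}$ has exactly $j\geq1$ poles, all simple. In the completion of $L(x)$, write $1+4\kappa=(1+4\kappa')^3$ with $\overline{\kappa}'=\overline{\kappa}$. The equation of~$X$ then splits into three quadratic equations permuted by~$\mu_3$. One of them is $(y/u)^2=1+4\kappa'$, and $y/u=1+2\xi$ turns it into $\xi^2+\xi=\kappa'$. We obtain three components of genus $j-1$, and $-1\in\mu_6$ acts on each by $\xi\mapsto\xi+1$, hence by $-1$ on its~$H^1$. Their primitive part has dimension $4(j-1)$.

\emph{The case $c=0$.} Put $w=1+2x$. Then $P(w^2)=4^mP_0(x^2+x)$ and $h=2w/P_0(x^2+x)$. By \eqref{eqn:h},
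\[ \phi=1+4\kappa,\qquad\overline{\kappa}=\frac{1}{\overline{P}_0(x^2+x)}. \]
This function has $2m$ poles, all simple. The Gauss valuation in~$x$ is $\sigma$-stable, and the primitive part has dimension $4(2m-1)=4g$.

\emph{The case $c=1$.} Put $w=1+8x$. Then $P(w^2)=16^mP_0(x+4x^2)$, and $h=1+8\beta$ with $\beta:=x+w/P_0(x+4x^2)$. The numbers $\alpha:=(1+\theta)/2$ and $\alpha':=(1-\theta)/2$ satisfy $\alpha+\alpha'=1$ and $\alpha\alpha'=7$, so they are units of~$R$. By \eqref{eqn:h},
\[ \phi=-\frac{\alpha+4\theta\beta}{\alpha'-4\theta\beta}=\frac{\alpha^2}{-7}\,(1+4\kappa),\qquad
\kappa=\frac{\theta\beta}{7(1-4\theta\beta/\alpha')}. \]
The unit $\alpha^2/(-7)$ is a sixth power, because $-7$ is a square in~$\Z_2$ and every unit of~$R$ is a cube. The function $\overline{\kappa}=x+1/\overline{P}_0(x)$ has $m+1$ poles, all simple, so these components contribute~$4m$. Their images under~$\sigma$ lie over the disjoint disc $w\equiv-1\pmod 8$ and contribute another~$4m$. The total is $8m=4g$.

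In both cases Lemma \ref{lem:components} shows that $B$, and hence~$A$, has good reduction.
\end{proof}

\section{Determining the endomorphisms}\label{sec:monodromy}

Fix a base point in~$U(\C)$, and let $\Pi:=\pi_1(U(\C))$ act on $V:=H^1(A(\C),\C)$. We find generators for this action and show that it is irreducible. Together these facts leave no room for extra endomorphisms.

\subsection*{The discriminant}
Let $\mathcal{D}\subset S_\C$ be the complement of~$U_\C$. Put $s=-z^2/27$, which is a local coordinate at each point of $Z:=\C\smallsetminus\{0,-c\}$; primes will denote derivatives with respect to~$s$. All roots of~$F$ lie in~$Z$, since $F(0)=\pm1$, and $F(-1)=-\eps$ when $c=1$. So they are the zeros in~$Z$ of
\begin{equation}\label{eqn:f}
f(z):=\frac{F(z)}{s(1+cz)}=\rho(z)+b_1+b_2s+\dots+b_{m-1}s^{m-2},
\end{equation}
where
\[ \rho(z):=s^{m-1}+\frac{(-1)^m}{s}+\frac{\eps z}{s(1+cz)}. \]

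\begin{lemma}\label{lem:disc}\ 
\begin{enumalph}
\item Fix $b_3,\dots,b_{m-1}$. For all but finitely many~$b_2$, the critical points of~$f$ in~$Z$ are nondegenerate and have distinct critical values.
\item The hypersurface $\mathcal{D}$ is irreducible. At a general point of~$\mathcal{D}$, the polynomial $F$ has one double root and no other multiple root, and its discriminant vanishes to first order in~$b_1$.
\item The locus where $F$ has a root of multiplicity at least~$3$ is nonempty and has codimension at least~$2$ in~$S_\C$.
\end{enumalph}
\end{lemma}

\begin{proof}
The function $f'-b_2$ is nonconstant and independent of~$b_2$, so $f'$ has simple zeros for all but finitely many~$b_2$. These zeros $z_i$ are algebraic functions of~$b_2$, and the derivative of the critical value $f(z_i)$ with respect to~$b_2$ is $s(z_i)$. If two critical values $f(z_i),f(z_j)$ agreed identically, we would get $z_j=-z_i$. Choosing $b_1$ to make this value zero would then contradict Lemma \ref{lem:coprime}. This proves~(a).

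The equations $f(z)=f'(z)=0$ determine $b_1$ and~$b_2$ from $z\in Z$ and $b_3,\dots,b_{m-1}$. So $\mathcal{D}$ is the image of an irreducible variety. As $b_1$ is the constant term in~\eqref{eqn:f}, the rest of~(b) follows from~(a).

By (b), the locus in~(c) is a proper closed subset of~$\mathcal{D}$. The rational function $\rho''$ has poles at $0$ and~$-c$ and does not vanish at~$\infty$, because $m\geq3$. It therefore has a zero $z_0\in Z$. Take $b_3=\dots=b_{m-1}=0$ and solve $f(z_0)=f'(z_0)=0$ for $b_1,b_2$. Then $z_0$ has multiplicity at least~$3$.
\end{proof}

The fundamental group of the complement of an irreducible hypersurface in affine space is generated by the meridians around its general points, and these are all conjugate. Applying Proposition \ref{prop:tame} to a formal arc transverse to~$\mathcal{D}$ gives the following.

\begin{corollary}\label{cor:meridian}
The group $\Pi$ is generated by the conjugates of a meridian~$\tau$, which acts on~$V$ with order~$3$ and with eigenvalues $\omega,\omega^2,1,\dots,1$.
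\end{corollary}

\subsection*{Counting points}
We use the following criterion \cite[Chapter 7]{Katz}, a consequence of Deligne's work on the Weil conjectures. Let $\mathcal{V}$ be a lisse sheaf, pure of weight~$1$, on a smooth geometrically connected variety~$T$ of dimension~$d$ over a finite field. Then the dimension of the algebra of geometric endomorphisms of~$\mathcal{V}$ equals
\[ \limsup_{r}\ r^{-d-1}\sum_{b\in T(\F_r)}\bigl|\operatorname{tr}(\operatorname{Frob}_b\mid\mathcal{V})\bigr|^2, \]
where $\F_r$ runs over the finite extensions of the ground field.

\begin{proposition}\label{prop:irred}
The representation of~$\Pi$ on~$V$ is irreducible.
\end{proposition}

\begin{proof}
By \eqref{eqn:BA}, it suffices to treat the lisse sheaf~$\mathcal{V}$ with stalks $H^1(X)_\psi$. It is geometrically semisimple, by Deligne. By generic base change, its algebra of geometric endomorphisms has the same dimension in characteristic~$0$ as in any large characteristic. So we work over a field~$\F_r$ of large characteristic with $r\equiv1\pmod6$.

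The trace of Frobenius at $b\in U(\F_r)$ is $-\sum_{z\in\PP^1(\F_r)}\chi(\phi(z))$, where $\chi$ is a character of $\F_r^\times$ of order~$6$ and $\chi(0)=\chi(\infty)=0$. Let $C(b)$ be the part of the sum with $z\in\F_r^\times$. It makes sense for every $b\in S(\F_r)$, and we bound the average of $|C(b)|^2$ over all these~$b$.

For $z\in\F_r^\times$ and $x=P(-z^2/27)$ we have
\[ \phi(z)=e\,\frac{(1+cz)x+\eps z}{(1-cz)x-\eps z}. \]
This is an invertible fractional linear function of~$x$, so the averages of $\chi(\phi(z))$ and of $\chi^2(\phi(z))$ over $x\in\F_r$ have absolute value at most~$1/r$. Since $b_1$ and~$b_2$ are free, the values of~$P$ at two distinct nonzero points are independent and uniformly distributed. Also $\phi(-z)=1/\phi(z)$. The average of $\chi(\phi(z))\overline{\chi(\phi(z'))}$ therefore has absolute value at most $1$ if $z'=z$, at most $1/r$ if $z'=-z$, and at most $1/r^2$ otherwise.

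Summing over $z$ and~$z'$, the average of $|C(b)|^2$ is at most $r+1$. The terms $z=0,\infty$ change the sum by at most~$2$. So the upper limit in the criterion is at most~$1$, and $\mathcal{V}$ is geometrically irreducible.
\end{proof}

\subsection*{The generic endomorphism ring}

\begin{proposition}\label{prop:end}
The geometric generic fiber of $A\to U_\Q$ has endomorphism ring~$\Z$.
\end{proposition}

\begin{proof}
Let $D\subseteq\End(V)$ be the complexification of this ring. It is a semisimple algebra, normalized by~$\Pi$, stable under complex conjugation, and it preserves the Hodge decomposition. By Proposition \ref{prop:irred}, the group $\Pi$ permutes the $D$-isotypic components of~$V$ transitively.

Suppose there is more than one component. By Corollary \ref{cor:meridian}, $\tau$ permutes them as a nonempty product of $3$-cycles. Each $3$-cycle contributes the dimension of a component to the multiplicity of the eigenvalue~$\omega$. So the components are lines and $\tau$ is a single $3$-cycle. Each line has Hodge type $(1,0)$ or $(0,1)$, so complex conjugation permutes the lines without fixed points. But complex conjugation commutes with~$\tau$, and an involution commuting with a $3$-cycle has a fixed point.

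Hence $V=W\otimes M$ with $D=\End(M)$, and $\dim W\geq2$ because $D$ preserves the Hodge decomposition. Suppose that $\dim M\geq2$. Every element of~$\Pi$ acts as a pure tensor; write $\tau=\tau_W\otimes\tau_M$, with both factors semisimple. If one factor were scalar, the same would hold for every element of~$\Pi$, and $V$ would be reducible. So neither is scalar. For each eigenline $W'\subset W$ of~$\tau_W$, the fixed vectors of~$\tau$ then form a proper subspace of $W'\otimes M$. Thus the fixed space of~$\tau$ has codimension at least $\dim W$, and by symmetry at least $\dim M$. This codimension is~$2$, so $2g=\dim V\leq4$, a contradiction. Therefore $D=\C$.
\end{proof}

\section{Examining the polarization}\label{sec:polarization}

Let $\lambda$ be the polarization of~$A$ induced by the principal polarization of~$\Jac(X)$. For a finite $\F_3[\Pi]$-module~$M$, let $\nu(M)$ be the number of composition factors of~$M$ on which $\Pi$ acts nontrivially. We will show that $\nu$ is even on~$A[3]$ and odd on the $3$-part of~$\ker\lambda$.

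\subsection*{Two hyperelliptic curves}
Define $Q$ by $Q(z^2)=eF(z)F(-z)$. The curve $H:=X/\mu_3$ has genus~$g$ and equation $v^2=Q(z^2)$, where $v=y^3F(-z)$. The involution $\sigma$ acts on it by $(z,v)\mapsto(-z,v)$. The quotients of~$H$ by~$\sigma$, and by the product of~$\sigma$ with the hyperelliptic involution, are
\[ H_+\colon v^2=Q(t),\qquad H_-\colon v^2=tQ(t). \]
So the eigenspace decomposition for~$\sigma$ is
\begin{equation}\label{eqn:Hpm}
\Jac(H)[3]\simeq\Jac(H_+)[3]\oplus\Jac(H_-)[3].
\end{equation}

\begin{lemma}\label{lem:hyper}
We have $\nu(\Jac(H_+)[3])=\nu(\Jac(H_-)[3])=1$.
\end{lemma}

\begin{proof}
Let $M:=H_1(H_\pm(\C),\F_3)$. By Lemmas \ref{lem:coprime} and \ref{lem:disc}(b), the curve $H_\pm$ acquires a single node at a general point of~$\mathcal{D}$, and this node is smoothed to first order by~$b_1$. By the Picard--Lefschetz formula, each meridian acts on~$M$ by $x\mapsto x\pm\langle x,\delta\rangle\delta$ for a vanishing cycle~$\delta$. Up to sign, the vanishing cycles form one $\Pi$-orbit.

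Let $W$ be their span and $W_0:=W\cap W^\perp$. Then $\Pi$ acts trivially on $W_0$ and on~$M/W$. If $x\in W\smallsetminus W_0$, then $\langle x,\delta\rangle\neq0$ for some~$\delta$, so the submodule generated by~$x$ contains~$\delta$ and hence~$W$. It follows that $W/W_0$ is either zero or a nontrivial simple module. It remains to find two vanishing cycles that pair nontrivially modulo~$3$.

By Lemma \ref{lem:disc}(c), there is a parameter at which $f$ has a zero~$z_0$ of multiplicity $j\geq3$. Near $t=z_0^2$, the function $z$ is a local coordinate and $F(-z)$ is a unit, so after rescaling~$v$ the family $H_\pm$ has local equation $v^2=f(z)$. By Lemma \ref{lem:disc}(a), a small change of~$b_2$ is a Morse perturbation of this $A_{j-1}$ singularity, with distinct critical values. As $b_1$ varies, the cycles that vanish at the $j-1$ critical points near~$z_0$ are vanishing cycles of meridians, and they form a basis of the Milnor lattice. Since $j\geq3$, this lattice contains two classes with intersection number~$1$. So the pairing on~$W$ is nonzero.
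\end{proof}

\subsection*{The kernel}

\begin{proposition}\label{prop:kernel}
The $3$-primary part of $\ker\lambda$ is contained in~$A[3]$, and
\[ \nu\bigl((\ker\lambda)[3]\bigr)=1,\qquad\nu(A[3])=2. \]
\end{proposition}

\begin{proof}
Let $\Lambda\subset H_1(X(\C),\Z_3)$ be the sublattice on which $-1\in\mu_6$ acts as~$-1$. It is unimodular for the intersection pairing. Let $\Lambda_0\subset\Lambda$ be the image of $H_1(H(\C),\Z_3)$ under the pullback $\Jac(H)\to\Jac(X)$. The cover $X\to H$ is ramified of degree~$3$, so this pullback is injective and multiplies the pairing by~$3$ \cite[Proposition 11.4.3, Lemma 12.3.1]{BL}. Thus $\Lambda_0$ is saturated in~$\Lambda$. Its orthogonal complement is $\Lambda_1:=H_1(B(\C),\Z_3)$. Writing ${}^\#$ for dual lattices, the unimodularity of~$\Lambda$ gives
\begin{equation}\label{eqn:glue}
\Lambda_1^\#/\Lambda_1\simeq\Lambda_0^\#/\Lambda_0\simeq\Jac(H)[3],
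\end{equation}
compatibly with $\Pi$, $\mu_6$, and~$\sigma$. Taking $\sigma$-invariants identifies the $3$-primary part of $\ker\lambda$ with $\Jac(H_+)[3]$. With Lemma \ref{lem:hyper}, this proves the assertions about~$\lambda$.

The lattice $\Lambda_1^\#$ is free of rank~$2g$ over $\Z_3[\sqrt{-3}]$. Since $\mu_3$ acts trivially on~\eqref{eqn:glue}, we have $\sqrt{-3}\,\Lambda_1^\#\subseteq\Lambda_1$. Both have index $3^{2g}$ in~$\Lambda_1^\#$, so they are equal. As $\Pi$ commutes with~$\sqrt{-3}$, the module $B[3]=\Lambda_1/3\Lambda_1$ is an extension of $\Jac(H)[3]$ by itself. By \eqref{eqn:Hpm} and Lemma \ref{lem:hyper}, $\nu(B[3])=4$. The composition factors of the $3$-torsion are invariant under isogeny, so \eqref{eqn:BA} gives $\nu(A[3])=2$.
\end{proof}

\section{Sieving, specializing, and verifying}\label{sec:sieve}

It remains to find integer parameters that meet the hypotheses of Section \ref{sec:reduction} at all primes at once, and that keep the generic behavior found in Sections \ref{sec:monodromy} and~\ref{sec:polarization}.

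\subsection*{Sieving}
Call $a\in\Z^{m-1}$ \defi{admissible} if $F$ is separable over~$\Q$, $P_0$ is separable modulo~$2$, $P$ is separable modulo~$3$, and $F$ has no root of multiplicity at least~$3$ modulo any prime $p\geq5$.

\begin{lemma}\label{lem:local}
For each prime~$p$, some $a\in\F_p^{m-1}$ satisfies the condition at~$p$.
\end{lemma}

\begin{proof}
Modulo~$2$, the only constraint on the monic polynomial~$P_0$ is $a_1=0$. Take $t^m+1$ if $m$ is odd and $t^m+t$ if $m$ is even; this is allowed because $m\geq3$. Modulo an odd prime, $P$ can be any polynomial of the form~\eqref{eqn:b}. For $p=3$, take $s^m+(-1)^m$ if $3\nmid m$ and $s^m+s+(-1)^m$ if $3\mid m$.

Let $p\geq5$, and suppose that $F$ vanishes to order at least~$3$ at a point~$z_0$ of degree~$d$ over~$\F_p$. Then $3d\leq2m+1$, so $d\leq m-1$. We have $z_0\neq0$ and $1+cz_0\neq0$. Put $s_0:=-z_0^2/27$. From $P(s_0)=-\eps z_0/(1+cz_0)$ we see that $z_0\in\F_p(s_0)$, so $s_0$ also has degree~$d$. Since $s$ is a local coordinate at~$z_0$, the vanishing at~$z_0$ determines $P$ modulo the cube of the minimal polynomial of~$s_0$. So a given~$z_0$ rules out a proportion at most $\max(p^{-3d},p^{1-m})$ of the parameters. There are at most $p^d/d$ conjugacy classes of points of degree~$d$, and the total proportion ruled out is at most
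\[ \sum_{d=1}^{m-1}\frac{p^d}{d}\bigl(p^{-3d}+p^{1-m}\bigr)\leq\frac1{p^2-1}+\frac1{m-1}+\frac1{p-1}\leq\frac1{24}+\frac12+\frac14<1.\qedhere \]
\end{proof}

The sieve of Ekedahl \cite{Ekedahl} (see also Poonen--Stoll \cite[\S 9]{PS}) says the following. Let $T$ be a closed subscheme of affine space over~$\Z$ whose generic fiber has codimension at least~$2$. Consider the integer points that satisfy given congruence conditions at finitely many primes and that avoid~$T$ modulo every other prime. Then this set has a density, equal to the absolutely convergent product of the local densities.

\begin{proposition}\label{prop:sieve}
The admissible vectors have positive density in~$\Z^{m-1}$.
\end{proposition}

\begin{proof}
Let $T$ be the closure of the locus in~$S$ where $F$ has a root of multiplicity at least~$3$. The sieve applies by Lemma \ref{lem:disc}(c), and every local density is positive by Lemma \ref{lem:local}. The vectors with $F$ inseparable over~$\Q$ have density zero.
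\end{proof}

\subsection*{Specializing}
We use Hilbert's irreducibility theorem in the form given by Serre \cite[\S\S 9, 10.6, 13]{Serre}. Fix a number field~$K_0$. For $a\in U(\Q)$ outside a thin set, the image of $\Gal_{K_0}$ in the automorphism group of the $3$-adic Tate module of~$A_a$ equals the image of $\pi_1(U_{K_0},a)$. In particular it contains the image of~$\Pi$, taken with base point~$a$. Moreover, a thin set has density zero in~$\Z^{m-1}$.

Let $\mathcal{A}$ be the set of admissible vectors outside the thin set for $K_0=\Q$. By Proposition \ref{prop:sieve}, it has positive density.

\subsection*{Verification}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $a\in\mathcal{A}$ and $A=A_a$.

For (a), the dimension was found in Section \ref{sec:family}. By Proposition \ref{prop:end} and Faltings's theorem on endomorphisms over finitely generated fields \cite{Faltings}, only scalars commute with an open subgroup of the generic $3$-adic Galois image. The Galois image for~$A$ is the same group. Every geometric endomorphism of~$A$ commutes with an open subgroup of it, and so lies in~$\Z$.

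Part (b) follows from Propositions \ref{prop:tame}, \ref{prop:three}, and~\ref{prop:two}.

For (c), each bad prime is at least~$5$, so its inertia group acts through the unique tame quotient of order~$3$. This quotient is killed by any extension whose ramification index is divisible by~$3$, and $A$ has good reduction over such an extension \cite{ST}. The field $\Q(\sqrt[3]{N})$ is totally ramified at the primes dividing~$N$. By Davenport--Heilbronn \cite{DH}, a positive proportion of the cubic fields of either signature are totally ramified at any given finite set of primes.

For (d), let $G\subseteq\Aut(A[3])$ be the image of~$\Pi$. By the hypothesis on~$K$, the groups $\Gal_K$ and $\Gal_\Q$ have the same image in $\Aut(A[3])$, and this image contains~$G$. Consider the finite $\Gal_K$-modules of $3$-power order whose composition factors all factor through this image. We extend $\nu$ to them additively, by restricting each composition factor to~$G$. By Proposition \ref{prop:kernel}, the Weil pairing defined by~$\lambda$ on $A[3]$ is nonzero, and $G$ preserves it. So $\mu_3$ is such a module, with trivial action of~$G$. Hence $\nu$ is invariant under Cartier duality.

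Let $\varphi\colon A_K\to A'$ be an isogeny, and suppose that $\lambda'$ is a polarization of~$A'$ over~$K$ of degree prime to~$3$. By (a), we have $\varphi^\vee\lambda'\varphi=j\lambda$ for a positive rational number~$j$. After replacing $\varphi$ by a multiple, $j$ is an integer. The kernel of~$\varphi^\vee$ is Cartier dual to that of~$\varphi$. Applying $\nu$ to the $3$-primary parts of the kernels of the two sides, and using Proposition \ref{prop:kernel}, we get
\[ 2\,\nu\bigl((\ker\varphi)[3^\infty]\bigr)=2\operatorname{ord}_3(j)+1, \]
which is impossible.

For (e), fix $a_0\in\mathcal{A}$ and let $K_0:=\Q(A_{a_0}[3])$. Suppose that $A_a$ is geometrically isogenous to~$A_{a_0}$. By (a), the geometric homomorphisms between them form a group isomorphic to~$\Z$, so $A_a$ is isogenous over~$\Q$ to a quadratic twist of~$A_{a_0}$. Then $\Gal_{K_0}$ acts through $\{\pm1\}$ on each composition factor of~$A_a[3]$. Its image cannot contain~$G$: this group is generated by elements of order dividing~$3$, and $\nu(A_a[3])\neq0$. So $a$ lies in the thin set for~$K_0$. Each geometric isogeny class thus accounts for a subset of~$\mathcal{A}$ of density zero, and there must be infinitely many of them.
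\end{proof}

For Corollary \ref{cor:main}, use (e) to choose $M$ geometrically nonisogenous varieties in each dimension. Take the cubic fields that are totally ramified at all of their bad primes, and discard the finitely many that are excluded by~(d). The lower bound $d(g)\geq2$ is the theorem of Abrashkin and Fontaine.

\begin{thebibliography}{99}

\bibitem{Abrashkin} V.~A. Abrashkin, \emph{Galois modules of group schemes of period $p$ over the ring of Witt vectors}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{51} (1987), 691--736.

\bibitem{BL} C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem{BK} A.~Brumer and K.~Kramer, \emph{Fields with no everywhere good abelian varieties}, arXiv:2603.17708.

\bibitem{CT} A.~Clemm and S.~Trebat-Leder, \emph{Elliptic curves with everywhere good reduction}, arXiv:1410.0651.

\bibitem{DS} A.~D\k{a}browski and M.~Sadek, \emph{Genus two curves with everywhere good reduction over quadratic fields}, arXiv:2109.00616.

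\bibitem{DH} H.~Davenport and H.~Heilbronn, \emph{On the density of discriminants of cubic fields. II}, Proc. Roy. Soc. London Ser. A \textbf{322} (1971), 405--420.

\bibitem{DM} P.~Deligne and G.~D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

\bibitem{Dembele} L.~Demb\'el\'e, \emph{On the existence of abelian surfaces with everywhere good reduction}, arXiv:1903.10394.

\bibitem{DK} L.~Demb\'el\'e and A.~Kumar, \emph{Examples of abelian surfaces with everywhere good reduction}, Math. Ann. \textbf{364} (2016), 1365--1392.

\bibitem{Ekedahl} T.~Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem{Ellenberg} J.~S. Ellenberg, \emph{Endomorphism algebras of Jacobians}, Adv. Math. \textbf{162} (2001), 243--271.

\bibitem{Faltings} G.~Faltings, \emph{Complements to Mordell}, in: G.~Faltings, G.~W\"ustholz et al., Rational points, Vieweg, 1984.

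\bibitem{Fontaine} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. \textbf{81} (1985), 515--538.

\bibitem{Howe} E.~W. Howe, \emph{Isogeny classes of abelian varieties with no principal polarizations}, in: Moduli of abelian varieties, Progr. Math. \textbf{195}, Birkh\"auser, 2001, 203--216.

\bibitem{Katz} N.~M. Katz, \emph{Rigid local systems}, Ann. of Math. Stud. \textbf{139}, Princeton University Press, 1996.

\bibitem{MSV} N.~Mascot, J.~Sijsling, and J.~Voight, \emph{A Prym variety with everywhere good reduction over $\Q(\sqrt{61})$}, arXiv preprint, 2019.

\bibitem{PS} B.~Poonen and M.~Stoll, \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. \textbf{150} (1999), 1109--1149.

\bibitem{Rumely} R.~S. Rumely, \emph{Arithmetic over the ring of all algebraic integers}, J. Reine Angew. Math. \textbf{368} (1986), 127--133.

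\bibitem{Schoof} R.~Schoof, \emph{Abelian varieties over cyclotomic fields with good reduction everywhere}, Math. Ann. \textbf{325} (2003), 413--448.

\bibitem{SOS} T.~Sekiguchi, F.~Oort, and N.~Suwa, \emph{On the deformation of Artin--Schreier to Kummer}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989), 345--375.

\bibitem{Serre} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem{ST} J.-P. Serre and J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. \textbf{88} (1968), 492--517.

\bibitem{SZ} A.~Silverberg and Yu.~G. Zarhin, \emph{Polarizations on abelian varieties}, Math. Proc. Cambridge Philos. Soc. \textbf{133} (2002), 223--233.

\bibitem{Takeshi} N.~Takeshi, \emph{Elliptic curves with good reduction everywhere over cubic fields}, Int. J. Number Theory \textbf{11} (2015), 1149--1164.

\end{thebibliography}

\end{document}
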